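\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{colon}{\medskipamount}{\medskipamount}{}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\Teich}{\operatorname{\mathsf{Teich}}}
\newcommand{\Per}{\operatorname{\mathsf{Per}}}
\newcommand{\Diff}{\operatorname{\mathsf{Diff}}}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Id}{\operatorname{Id}}
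\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\pstep}{\noindent{\bf Proof. Step 1: }}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1: }}
\newcommand{\eop}{\nobreak\ $\blacksquare$\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Non-K\"ahler points in the symplectic\\[2mm]
Teichm\"uller space of a hyperk\"ahler manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Amerik and Verbitsky described the Teichm\"uller space of symplectic
structures of K\"ahler type on a hyperk\"ahler manifold of maximal holonomy:
each component is identified with the set of positive classes in
$H^2(M,\R)$. They asked whether the surrounding component of the
Teichm\"uller space of all symplectic structures is Hausdorff, which would
remove the words ``of K\"ahler type'' from their theorem. We show that the
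answer is negative for generalized Kummer manifolds of every complex dimension
$2n\geq 4$. Over each point of a dense union of hyperplanes in the positive
cone, this component contains a family of pairwise non-separable points
indexed by $\Z^4$. All of them are limits of K\"ahler forms, exactly one is of
K\"ahler type, and they represent infinitely many symplectomorphism classes.
The forms are obtained by a twist along an MBM locus, and distinguished by a
vanishing theorem for intersection numbers of Lagrangian submanifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the main result}

For a compact manifold $M$, let $\Teich_s$ be the space of symplectic forms on
$M$, with the $C^\infty$-topology, divided by the group $\Diff_0$ of
diffeomorphisms isotopic to the identity. Moser's theorem implies that the
{\bf period map} $\Per_s:\Teich_s\to H^2(M,\R)$, $\omega\mapsto[\omega]$, is a
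local homeomorphism. A symplectic form is {\bf of K\"ahler type} if it is
K\"ahler for at least one complex structure on $M$.

Suppose that $M$ is hyperk\"ahler of maximal holonomy, with
Bogomolov--Beauville--Fujiki form $q$, and put
$\Pos:=\{v\in H^2(M,\R)\mid q(v,v)>0\}$. The K\"ahler forms of all
deformations of $M$ fill an open subset $\K\subset\Teich_s$, which we call the
{\bf K\"ahler sheet}. By the main theorem of Amerik and Verbitsky \cite{AV1},
$\Per_s$ maps $\K$ diffeomorphically onto $\Pos$.

One would like to know whether $\K$ is a whole connected component of
$\Teich_s$. Equivalently, one asks whether the component containing $\K$ is
Hausdorff; this is \cite[Question 1.4]{AV1}. We prove that it need not be, and
that the cohomology class does not determine a form in this component even up
to diffeomorphisms and finite ambiguity.

\begin{theorem}\label{main}
Let $M$ be a deformation of a generalized Kummer variety of complex dimension
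$2n\geq4$. There is an MBM class $z\in H_2(M,\Z)\subset H^2(M,\Q)$, with
$q(z,z)=-\frac{n^2}{2n+2}$, such that every $v\in\Pos$ orthogonal to a
monodromy translate of $z$ is the class of symplectic forms $\omega_u$,
$u\in\Z^4$, with the following properties.
\begin{description}
\item[(i)] The form $\omega_0$ belongs to $\K$. For $u\neq0$, the form
$\omega_u$ is not of K\"ahler type.
\item[(ii)] The $\omega_u$ are $C^\infty$-limits of forms from $\K$. They
define pairwise distinct and pairwise non-separable points in the connected
component of $\Teich_s$ containing $\K$.
\item[(iii)] Infinitely many of the manifolds $(M,\omega_u)$ are pairwise
non-symplectomorphic.
\end{description}
Such classes $v$ are dense in $\Pos$.
\end{theorem}

\pf See Theorem \ref{general} and the end of Section \ref{sec-teich}. \eop

The idea is to find a coisotropic submanifold $C\subset M$ which is a
$\C\PP^{n-1}$-bundle over a 4-torus $B$. We cut out a neighbourhood of $C$ and
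glue it back by the geodesic flow of the fibres, run for a time given by a map
$u:B\to S^1$. An arbitrarily small change of the cohomology class undoes this
operation. However, the operation changes the Maslov class of $C$. By Floer
theory, a non-zero Maslov class restricts the action of symplectomorphisms on
cohomology, and the theorem of Amerik and Verbitsky gives a K\"ahler form too
many symplectomorphisms to obey this restriction.

\subsection{Non-separable symplectic structures}

The first cohomologous, deformation equivalent, non-isotopic symplectic forms
were found by McDuff \cite{McD}, on $S^2\times S^2\times T^2$. Smith and Ward
\cite{SW} have recently obtained simply connected examples of the form
$S^2\times Y$. These arguments use holomorphic spheres, while a generic
hyperk\"ahler manifold contains no curves. Lou and Zhang \cite{LZ} construct
infinitely many non-isotopic cohomologous forms on $T^4$; theirs are all of
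K\"ahler type and all symplectomorphic. For the space of K\"ahler forms in
real dimension four, see Li and Ning \cite{LN}. We know of no earlier example
of a non-K\"ahler symplectic deformation of a hyperk\"ahler manifold of
maximal holonomy.

Several ideas used here are due to Seidel. He showed that a squared Dehn twist
becomes symplectically trivial after a small deformation of the form
\cite{S2}, and he introduced twists along $\C\PP^k$ and computed their effect
on gradings \cite{S1}. In \cite{S3} he used blow-ups along symplectic mapping
tori to produce deformation equivalent, non-symplectomorphic manifolds; see
also Kartal \cite{Ka}. Section \ref{sec-twist} is a fibred version of the
mapping torus construction, performed inside a simply connected manifold. The
observation that a Hamiltonian loop which shifts gradings makes Floer
cohomology periodic is also from \cite{S1}. Our loop is not Hamiltonian, and
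Theorem \ref{vanishing} gets around this by passing to finite covers.

The construction needs odd cohomology (Remark \ref{odd}). It says nothing
about K3 surfaces, their Hilbert schemes, or O'Grady's manifolds, and we leave
the following question open.

\begin{question}
Is the K\"ahler sheet closed in $\Teich_s$ when $H^{\rm odd}(M,\Q)=0$?
\end{question}

\section{Hyperk\"ahler manifolds and Floer cohomology: basic results}

This section collects the known results on which the proof depends.

\subsection{Hyperk\"ahler manifolds and monodromy}

\begin{definition}
A {\bf simple} hyperk\"ahler manifold, or one of {\bf maximal holonomy}, is a
simply connected compact K\"ahler manifold $(M,I)$ such that $H^{2,0}(M)$ is
spanned by a holomorphic symplectic form $\Omega$. We write $\dim_\C M=2n$.
\end{definition}

The form $q$ has signature $(3,b_2-3)$, and $\int_M a^{2n}$ is a fixed
positive multiple of $q(a,a)^n$ (Fujiki's formula). We use $q$ to view
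$H_2(M,\Z)$ inside $H^2(M,\Q)$. A class of negative square is {\bf MBM} if it
is proportional to the class of a rational curve on a deformation of $M$ whose
Picard group has rank one.

Let $\Teich$ be the connected component of $I$ in the Teichm\"uller space of
complex structures of hyperk\"ahler type. The K\"ahler sheet
$\K\subset\Teich_s$ consists of the K\"ahler forms of the structures in
$\Teich$. It contains $\Re\Omega$, by hyperk\"ahler rotation. The
{\bf monodromy group} is the image in $O(H^2(M,\Z),q)$ of the group of
diffeomorphisms preserving $\Teich$.

\begin{theorem}\label{sheet}
(\cite[Theorem 5.1]{AV1} and its proof) The sheet $\K$ is open in $\Teich_s$,
and $\Per_s:\K\to\Pos$ is a diffeomorphism.
\end{theorem}

\begin{theorem}\label{monodromy}
(\cite{V2}) The monodromy group has finite index in $O(H^2(M,\Z),q)$.
\end{theorem}

\begin{theorem}\label{llv}
(\cite{V1}, \cite{LL}) The Lie algebra generated by the Lefschetz operators on
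$H^*(M,\R)$ and their duals contains a subalgebra $\mathfrak g$, defined over
$\Q$, which acts by derivations of degree zero and restricts isomorphically
onto $\mathfrak{so}(H^2(M,\R),q)$. It contains the Weil operator $W$, equal to
$i(a-b)$ on $H^{a,b}(M)$.
\end{theorem}

For an MBM class $z$, let $\Teich_z^{\min}\subset\Teich$ be the set of complex
structures in which a positive multiple of $z$ is the class of an extremal
rational curve. For $I\in\Teich_z^{\min}$, the {\bf MBM locus} $Z_I$ is the
union of all rational curves on $(M,I)$ of class proportional to $z$.

\begin{theorem}\label{loci}
(\cite[Sections 1.2--1.4]{AV2}) Let $b_2(M)>5$, and let $z$ be the class of an
extremal rational curve, with $q(z,z)<0$. Then $z$ is MBM, and every period
point orthogonal to $z$ is the period of some $I\in\Teich_z^{\min}$. Each
$Z_I$ is a complex subvariety, and the pairs $(M,Z_I)$,
$I\in\Teich_z^{\min}$, are real analytically isomorphic to each other.
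\end{theorem}

\subsection{Lagrangian Floer cohomology}

Let $X$ be a compact symplectic manifold, and $\Theta$ a trivialization of the
canonical bundle of a compatible almost complex structure.

\begin{definition}
For an oriented Lagrangian submanifold $L\subset X$, the argument of $\Theta$
on oriented bases of $TL$ is a map $L\to\R/2\pi\Z$. Its homotopy class in
$H^1(L,\Z)$ will be called the {\bf Maslov class} of $L$ (it is half of the
usual one). A {\bf grading} of $L$ is a lift of this map to $\R$.
\end{definition}

A transverse intersection point of two graded Lagrangians has an integer
degree \cite{S1}. Its parity gives the local intersection sign, up to an
overall convention. Adding $2\pi$ to one of the gradings changes the degree by
$\pm2$.

Below, cochains have coefficients in the Novikov ring over $\Q$, with variable
$T$, and $e^b:=\sum_{j\geq0}b^{\otimes j}$.

\begin{theorem}\label{fooo}
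(Fukaya--Oh--Ohta--Ono, \cite[Chapters 3 and 4]{FOOO}; part (b) is Theorem
3.8.9 there) Let $L_1,L_2\subset X$ be compact connected graded Lagrangian
submanifolds, such that $w_2(L_1)$ and $w_2(L_2)$ are restrictions of one class
in $H^2(X,\Z/2)$. Let $\iota:L\to X$ be either of them.
\begin{description}
\item[(a)] The cochains on $L$ carry a gapped filtered $A_\infty$-structure
$\mathfrak m$ deforming the classical one. A cochain $b$ of degree 1 and
positive valuation is called {\bf bounding} if $\mathfrak m(e^b)=0$.
\item[(b)] There is a filtered map $\mathfrak p$ from cyclically invariant
tensors of cochains on $L$ to cochains on $X$. On tensors of length one it
equals the Gysin map $\iota_!$, modulo terms of higher valuation. If $\hat d$
is the bar differential and $\delta$ the coboundary on $X$, then
$\mathfrak p\hat d+\delta\mathfrak p$ vanishes on tensors of positive length.
Its value on $1$ represents, up to sign, the class given by the two-point
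genus zero Gromov--Witten invariants of $X$ in non-zero homology classes, with
one insertion $[L]$.
\item[(c)] Bounding cochains on $L_1$ and $L_2$ define a $\Z$-graded vector
space $HF^*(L_1,L_2)$ over the Novikov field. For transverse $L_1,L_2$ it is
the cohomology of a complex with basis $L_1\cap L_2$. It is unchanged by a
Hamiltonian isotopy of $L_2$, if the grading and the bounding cochain are
transported along the isotopy.
\end{description}
\end{theorem}

The next statement also goes back to \cite{FOOO}; we recall the argument.

\begin{corollary}\label{unobstructed}
Suppose that the genus zero Gromov--Witten invariants of $X$ in non-zero
classes vanish, and that $H^*(X,\Q)\to H^*(L,\Q)$ is onto. Then $L$ has a
bounding cochain.
\end{corollary}

\pf We construct $b$ by induction on the valuation, starting from $b=0$. Let
$T^\lambda o$ be the leading term of $\mathfrak m(e^b)$. The
$A_\infty$-relations show that $o$ is a cocycle. By (b), the cochain
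\[
\mathfrak p(\hat d\,e^b)=\mathfrak p(e^b\otimes\mathfrak m(e^b)\otimes e^b)
=T^\lambda\iota_!o+\text{higher terms}
\]
is a coboundary, so $\iota_![o]=0$. By Poincar\'e duality, $\iota_!$ is
injective. Hence $o$ is exact, and a correction of $b$ of order $T^\lambda$
removes it. The exponents lie in a discrete monoid, so the process converges.
\eop

\section{Ruled tori in hyperk\"ahler manifolds}

\subsection{Ruled tori and adapted symplectic forms}

\begin{definition}
A {\bf ruled torus} in a simple hyperk\"ahler manifold $M$ is a complex
submanifold $\iota:C\to M$ of codimension $k$, $0<k<n$, with a holomorphic
$\C\PP^k$-bundle $p:C\to B$ over a compact complex torus, such that some class
$h\in H^2(M,\Z)$ has degree 1 on the lines in the fibres. The class of these
lines is denoted by $z$.
\end{definition}

Holomorphic forms on $C$ come from $B$, so $\Omega|_C=p^*\Omega_B$. The rank of
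$\Omega|_C$ is at least $2n-2k=\dim B$. Therefore $\Omega_B$ is symplectic, $C$
is coisotropic, and the normal bundle of $C$ is dual to the relative tangent
bundle $T_p$. Consider the maps of integral cohomology
\[
P:=\iota_!p^*:H^*(B)\to H^{*+2k}(M),\qquad
P^t:=p_!\iota^*:H^{*+2k}(M)\to H^*(B).
\]
Since $\iota^*\iota_!$ is multiplication by the Euler class of $T_p^*$, we have
\begin{equation}\label{euler}
P^tP=c\cdot\Id,\qquad c:=(-1)^k(k+1).
\end{equation}

\begin{remark}\label{odd}
In particular, $H^1(B,\Q)$ embeds into $H^{2k+1}(M,\Q)$.
\end{remark}

\begin{definition}
A symplectic form $\omega$ on $M$ is {\bf adapted} to $C$ if it is joined to
$\Re\Omega$ by a path of symplectic forms, and $\omega|_C=p^*\beta$ for a
constant symplectic form $\beta$ on $B$. In this case the graph
\[
\Gamma:=\{(x,p(x))\mid x\in C\}\subset(M\times B,\ \omega-\beta)
\]
is Lagrangian. The canonical bundle of $(M,\omega)$ has a trivialization,
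unique up to homotopy because $\pi_1(M)=0$. Multiply it by a constant one on
$B$. We denote by $m(\omega)\in H^1(\Gamma,\Z)=H^1(B,\Z)$ the resulting Maslov
class of $\Gamma$.
\end{definition}

The form $\Re\Omega$ is adapted. Notice that $\beta$ depends only on
$[\omega]$, and is rational when $[\omega]$ is. The following lemma will reduce
our problems to this case.

\begin{lemma}\label{perturb}
There are closed 2-forms $\alpha_a$, depending linearly on
$a\in z^\bot\subset H^2(M,\R)$, with $[\alpha_a]=a$ and the following
properties. If $\omega$ is adapted and $a$ is small, then $\omega+\alpha_a$ is
adapted and $m(\omega+\alpha_a)=m(\omega)$. If $f^*\omega_2=\omega_1$ for a
diffeomorphism $f$ and symplectic forms $\omega_j$, then for all sufficiently
small $a$ with $f^*a=a$ there is $f'$ isotopic to $f$ with
$f'^*(\omega_2+\alpha_a)=\omega_1+\alpha_a$.
\end{lemma}

\pf By the Leray--Hirsch theorem, a class $a\in z^\bot$ restricts on $C$ to a
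pullback from $B$. Choose $\alpha_a$ so that $\alpha_a|_C$ is the pullback of a
constant form. The first claim follows by continuity. For the second, apply
Moser's theorem to the segment between $\omega_1+f^*\alpha_a$ and
$\omega_1+\alpha_a$. \eop

\subsection{Generalized Kummer manifolds}

\begin{proposition}\label{kummer}
Let $M$ be of generalized Kummer type, $n\geq2$. There is an MBM class $z$ with
$q(z,z)=-\frac{n^2}{2n+2}$ such that, for every $I\in\Teich_z^{\min}$, the
locus $Z_I$ is a ruled torus with $k=n-1$ and $\dim_\C B=2$.
\end{proposition}

\pstep We first find one such $I$. Let $A$ be an abelian surface with
$NS(A)=\Z H$, $H^2=2$, and consider the Mukai vectors
\[
\mathbf v=(n,H,-1),\quad \mathbf v^2=2n+2;\qquad
\mathbf v_0=(n,H,0),\quad \mathbf v_0^2=2.
\]
For sheaves with $c_1=H$, semistability is equivalent to slope stability. We
use the following facts from \cite[Introduction, Theorems 0.1 and 0.2]{Y}. The
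Mukai vector of a stable sheaf has non-negative square. The moduli spaces
$M(\mathbf v)$ and $M(\mathbf v_0)$ have Albanese maps $\mathfrak a$ to
$A\times\hat A$, given by the determinants of the Fourier--Mukai transform and
of the sheaf itself. For $\mathbf v_0$ this map is an isomorphism. For
$\mathbf v$ its fibre is of generalized Kummer type and of dimension $2n$; we
identify it with $(M,I_0)$ for some $I_0\in\Teich$. The Mukai homomorphism
$\theta:\mathbf v^\bot\to H^2(M,\Z)$ is an isometry, so $b_2(M)=7$.

The vector $(n,H,j)$ has square $2-2nj$, which is negative for $j\geq1$. Taking
double duals, we see that all $V\in M(\mathbf v_0)$ are locally free, and that
the non-locally free sheaves in $M(\mathbf v)$ are exactly the kernels $F$ of
surjections $V\to\mathcal O_x$, where $V\in M(\mathbf v_0)$ and $x\in A$. These
surjections, up to scalars, form a $\C\PP^{n-1}$-bundle over
$A\times M(\mathbf v_0)$. The inclusion $F\subset V$ is recovered from $F$ by
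restricting to $A\setminus\{x\}$ and taking the direct image, and the same
holds for first order deformations. Hence this bundle is embedded in
$M(\mathbf v)$. Since $\mathfrak a(F)=\mathfrak a(V)\pm(x,0)+\text{const}$, its
intersection $C$ with the Albanese fibre is a $\C\PP^{n-1}$-bundle over $A$.

\step2 On a fibre of $C$ the universal sheaf is the kernel of
$V\boxtimes\mathcal O\to\mathcal O_x\boxtimes\mathcal O(1)$. Therefore the
degree of $\theta(y)$ on a line is the rank component of $y$. We may take
$h=\theta(1,D,0)$, where $D\in H^2(A,\Z)$ and $D\cdot H=-1$. Thus $C$ is a
ruled torus. It also follows that $z$ is, up to sign, the projection of
$(0,0,1)$ to $\mathbf v^\bot$, which has square $-n^2/(2n+2)$.

The morphism to the Uhlenbeck space identifies two of our sheaves exactly when
they have the same double dual and the same singular point
\cite[Section 8.2]{HL}. Its target is projective, and its non-trivial fibres on
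$M$ are the fibres of $C$. Hence $z$ is extremal and $Z_{I_0}=C$.

\step3 Let $I\in\Teich_z^{\min}$ be arbitrary. By Theorem \ref{loci}, the
subvariety $Z=Z_I$ is a smooth submanifold, hence a complex one, and the pair
$(M,Z)$ is diffeomorphic to $(M,C)$. In particular, $\pi_1(Z)=\Z^4$, and
$\Lambda^2H^1(Z)$ embeds into $H^2(Z)$ with codimension one. This forces
$H^{2,0}(Z)=\Lambda^2H^{1,0}(Z)$, so $\Omega|_Z$ is a product of two
holomorphic 1-forms. As $Z$ has codimension $n-1$, the rank of $\Omega|_Z$ is
at least 2 everywhere. Therefore the Albanese map $Z\to B$ is a submersion onto
a two-dimensional torus.

Each fibre $F$ is homotopy equivalent to the universal cover of $Z$, hence to
$\C\PP^k$, $k=n-1$. It is projective and covered by rational curves, and all
curves on it have class proportional to $z$. A rational curve $R\subset F$
deforms in $M$ with at least $2n-2$ parameters \cite{R}. These deformations lie
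in the fibres of $Z\to B$, so $R$ deforms in $F$ with at least $2k-2$
parameters. If $R$ passes through a very general point of $F$, it is free, and
this count gives $-K_F\cdot R\geq k+1$. By \cite{CMS}, a uniruled projective
$k$-fold with this property is $\C\PP^k$. Thus $Z\to B$ is a $\C\PP^k$-bundle.
Finally, a line generates $\pi_2(Z)$, so the existence of $h$ depends only on
the diffeomorphism type of $(M,Z)$. \eop

\section{Twisting along a ruled torus}\label{sec-twist}

\begin{proposition}\label{twist}
Let $C\subset M$ be a ruled torus and $\omega$ an adapted form. There are a
closed 2-form $\eta$ and a number $s_0>0$ with the following property. For each
$u\in H^1(B,\Z)$ there is a smooth family of symplectic forms $\omega_u(s)$,
$0\leq s\leq s_0$, such that
\begin{description}
\item[(a)] for $s>0$, the form $\omega_u(s)$ is isotopic to
$\omega(s):=\omega+s\eta$;
\item[(b)] the form $\omega_u:=\omega_u(0)$ is adapted, $[\omega_u]=[\omega]$,
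and $m(\omega_u)=m(\omega)+ku$.
\end{description}
\end{proposition}

\pstep We begin with the magnetic geodesic flow of $\C\PP^k$. Write
\[
Q:=T^*\C\PP^k=\{(x,y)\in\C^{k+1}\times\C^{k+1}\mid |x|=1,\ x^*y=0\}/U(1),
\qquad r:=|y|,
\]
where $x^*$ is the conjugate transpose. For $s\in\R$, the 1-form
$\lambda_s=\Re((y+isx)^*dx)$ is $U(k+1)$-invariant, and has constant value $s$
on the generator of $U(1)$. Hence $d\lambda_s$ descends to a closed form
$\varpi_s$ on $Q$, and $\varpi_0$ is the canonical symplectic form. Put
\[
A_s:=yx^*-xy^*+2is\,xx^*\in\mathfrak u(k+1),\qquad \rho_s:=\sqrt{r^2+s^2}.
\]
For the scalar product $\langle\xi,\xi'\rangle=-\frac12\operatorname{tr}\xi\xi'$
one has $\lambda_s(\xi)=\langle A_s,\xi\rangle$. So $A_s$ is a moment map:
$\varpi_s(\xi,\cdot)=-d\langle A_s,\xi\rangle$. Since
$\rho_s^2=|A_s|^2-s^2$, the vector field $Y_s$ given at each point by the action
of $\pi A_s/\rho_s$ satisfies
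\[
\varpi_s(Y_s,\cdot)=-dH_s,\qquad H_s:=\pi\rho_s.
\]
Its flow preserves $A_s$ and $r$, and equals
$\sigma^s_t=\exp(\pi tA_s/\rho_s)$.

For $y\neq0$, the eigenvalues of $A_s$ on the span of $x$ and $y$ are
$i(s\pm\rho_s)$. Therefore $\sigma^s$ is an action of $\R/\Z$, free outside the
zero section. It is defined and smooth in all variables except where $r=s=0$.
For $s\neq0$ it fixes the zero section pointwise.

\step2 Write $C=E\times_G\C\PP^k$ as a smooth bundle, where $E\to B$ is a
principal bundle with group $G=PU(k+1)$ and connection form $\vartheta$. Let
$N:=E\times_GQ$; we keep the letter $p$ for its projection to $B$. The closed
form
\[
p^*\beta+\varpi_s+d\langle A_s,\vartheta\rangle
\]
descends from $E\times Q$ to $N$, and is affine in $s$. Write it as
$\omega_N+s\eta_N$. The form $\omega_N$ is symplectic near the zero section
$C$, which is coisotropic, and $\omega_N|_C=p^*\beta$. By the coisotropic
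neighbourhood theorem \cite{G}, we may identify neighbourhoods of $C$ in
$(N,\omega_N)$ and in $(M,\omega)$.

By Leray--Hirsch, $\eta_N+p^*\beta'$ is cohomologous to a multiple of $h$ for
some closed form $\beta'$ on $B$. It therefore extends from a small
neighbourhood $\{r<3\delta\}$ to a closed form $\eta$ on $M$. Choose $s_0$ so
that $\omega(s)=\omega+s\eta$ is symplectic for $s\in J:=[0,s_0]$. The action
$\sigma^s$ commutes with $G$ and preserves $A_s$. Hence it induces a fibrewise
action on $\{r<3\delta\}$, and $\omega(s)(Y_s,\cdot)=-dH_s$ there.

Represent $u$ by a homomorphism $B\to\R/\Z$, pull it back to $N$, and put
$\Phi_s(x):=\sigma^s_{u(x)}(x)$. This diffeomorphism preserves $r$ and $u$, and
\begin{equation}\label{pullback}
\Phi_s^*\omega(s)=\omega(s)+dH_s\wedge du.
\end{equation}
Moreover, $du(Y_s)=0$, so $u$ Poisson commutes with every smooth function $F$
which depends only on $r$. It follows that
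\begin{equation}\label{volume}
(\omega(s)+dF\wedge du)^{2n}=\omega(s)^{2n},
\end{equation}
and all these forms are symplectic.

\step3 Glue a manifold $\mathcal M$ from the outer chart
$(M\setminus\{r\leq\delta\})\times J$ and the inner chart
$\{r<2\delta\}\times J$, identifying an inner point $(x,s)$, $r(x)>\delta$,
with the outer point $(\Phi_s(x),s)$. The projection $\mathcal M\to J$ is a
proper submersion. Let $\chi(r)$ be a smooth function which vanishes near $0$
and equals 1 for $r\geq\delta$. By \eqref{pullback} and \eqref{volume}, the
forms $\omega(s)$ in the outer chart and $\omega(s)+d(\chi H_s)\wedge du$ in the
inner chart define symplectic forms $\tilde\omega(s)$ on the fibres
$\mathcal M_s$. They depend smoothly on $s$, including at $s=0$.

For $s>0$, the map $\Phi_s$ is defined on the whole inner chart. Together with
the identity on the outer chart, it gives a diffeomorphism
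$F_s:\mathcal M_s\to M$, which takes $\tilde\omega(s)$ to
\begin{equation}\label{exact}
\omega(s)+d\big((\chi-1)H_s\big)\wedge du.
\end{equation}
The second summand is exact on $M$. By \eqref{volume}, the segment from
\eqref{exact} to $\omega(s)$ consists of symplectic forms, so its ends are
isotopic.

By Ehresmann's theorem, there is a smooth family of diffeomorphisms
$\Psi_s:M\to\mathcal M_s$ with $\Psi_{s_0}=F_{s_0}^{-1}$. Since $\Phi_{s_0}$
fixes $C$, we can arrange that each $\Psi_s|_C$ is the inclusion of $C$ into
the inner chart. Put $\omega_u(s):=\Psi_s^*\tilde\omega(s)$. For $s>0$ we have
$F_s\Psi_s\in\Diff_0$, which proves (a). By continuity, $[\omega_u]=[\omega]$.
Also $\omega_u|_C=\omega|_C$, so $\omega_u$ is adapted.

\step4 It remains to find the Maslov class. Choose trivializations
$\tilde\Theta_s$ and $\Theta_s$ of the canonical bundles of
$(\mathcal M_s,\tilde\omega(s))$ and $(M,\omega(s))$, continuous in $s\in J$.
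Near $C$ the inner chart identifies the two symplectic forms, so we can compare
the trivializations along $C$. The class of $\tilde\Theta_s/\Theta_s$ in
$H^1(C,\Z)$ does not depend on $s$, and for $s=0$ it is
$m(\omega_u)-m(\omega)$.

We compute it for $s>0$. At points of $C$ we have $dH_s=0$, so the segment from
\eqref{exact} to $\omega(s)$ is constant there. Hence $\tilde\Theta_s$ is
homotopic along $C$ to $\Phi_s^*\Theta_s$. At $x\in C$, the differential of
$\Phi_s$ is the linearized action of $u(x)\in\R/\Z$. This action is trivial on
$TC$ and has $k$ normal weights. They equal $\pm1$ because the action is free
off $C$, and they have the same sign because $H_s$ has a minimum along $C$.
Thus $m(\omega_u)-m(\omega)=\pm ku$, with a sign independent of $u$. Replacing
$u$ by $-u$ if necessary, we obtain (b). \eop

\section{Maslov classes and intersection numbers}

\subsection{A vanishing theorem}

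\begin{theorem}\label{vanishing}
Let $M$ be a compact symplectic manifold with trivialized canonical bundle,
deformation equivalent to a K\"ahler manifold without rational curves. Let $B$
be a torus with a constant rational symplectic form $\beta$. Let
$L_1,L_2\subset X:=M\times B$ be compact oriented Lagrangian submanifolds such
that
\begin{description}
\item[(a)] for every connected finite cover $\tilde B\to B$, the rational
cohomology of $M\times\tilde B$ surjects onto that of the preimage of each
$L_j$;
\item[(b)] $w_2(L_1)$ and $w_2(L_2)$ are restrictions of one class on $X$;
\item[(c)] for the product trivialization $\Theta_0$, constant along $B$, the
Maslov classes of $L_1$ and $L_2$ are restrictions of the same non-zero class
$u\in H^1(B,\Z)$.
\end{description}
Then $[L_1]\cdot[L_2]=0$.
\end{theorem}

\pstep After a Hamiltonian perturbation, $L_1$ and $L_2$ are transverse. View
$u$ as a homomorphism $B\to\R/\Z$. By (c), both $L_j$ admit gradings with
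respect to $\Theta:=e^{-2\pi iu}\Theta_0$. Fix them, and choose $D$ such that
all points of $L_1\cap L_2$ have degrees in $[-D,D]$.

Take a vector $w$ in the lattice of $B$ with $u(w)>D$. Since $\beta$ is
rational, $\beta(w,\cdot)$ is proportional to $dt$ for a surjective
homomorphism $t:B\to\R/\Z$ with connected fibres. Notice that $dt(w)=0$. Let
$X_N\to X$ be the cyclic cover of degree $N$ on which $t$ lifts to a function
with values in $\R/N\Z$, and $X_\infty$ the infinite cyclic cover. Denote the
graded preimages of $L_j$ by $L_j^N$.

For finite $N$, the manifold $X_N$ deforms to a K\"ahler manifold without
rational curves. By (a) and Corollary \ref{unobstructed}, both $L_j^N$ have
bounding cochains. Their Floer complex lies in degrees $[-D,D]$ and has Euler
characteristic $\pm N[L_1]\cdot[L_2]$. Therefore
\begin{equation}\label{lower}
\sum_{|d|\leq D}\dim HF^d(L_1^N,L_2^N)\ \geq\ N\,\big|[L_1]\cdot[L_2]\big|.
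\end{equation}
We shall bound the left hand side independently of $N$.

\step2 For a smooth function $a(t)$, let $\phi_a$ be the time-one map of the
vector field $a(t)w$ on $X_N$ or $X_\infty$. On $X_N$ this field is Hamiltonian
if $a$ has mean zero. On a region where $a\equiv\pm1$, the map $\phi_a$ is the
identity. However, the flow there preserves $\Theta_0$ and turns the phase of
$\Theta$ through $\mp2\pi u(w)$. So on such a region $\phi_a(L_2^N)$ coincides
with $L_2^N$, while the degrees of its intersection points with $L_1^N$ are
shifted by $2u(w)$, up or down. They all leave $[-D,D]$.

\step3 Fix a smooth function $a_0$ on $\R$, equal to $-1$ for $t\leq-1$ and to
$1$ for $t\geq1$. Each of the two Lagrangians $\phi_{\pm a_0}(L_2^\infty)$ can
be made transverse to $L_1^\infty$ by a Hamiltonian isotopy supported in
$\{|t|<2\}$. Let $K_\pm$ be the resulting numbers of intersection points in the
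compact set $\{|t|\leq2\}$.

For even $N\geq10$, define $a$ on $\R/N\Z$ by $a=a_0$ on $[-2,N/2-2]$ and
$a(t+N/2)=-a(t)$. It is smooth and has mean zero. Apply $\phi_a$ to $L_2^N$,
followed by copies of the two perturbations near $t=0$ and $t=N/2$. The result
is Hamiltonian isotopic to $L_2^N$ and transverse to $L_1^N$. By Step 2, at
most $K_++K_-$ of its intersection points with $L_1^N$ have degree in $[-D,D]$.
By Theorem \ref{fooo}(c), the left hand side of \eqref{lower} is at most
$K_++K_-$. Letting $N\to\infty$ gives $[L_1]\cdot[L_2]=0$. \eop

\subsection{A trace identity for symplectomorphisms}

We return to a ruled torus $C\subset M$. Write $\str$ for the alternating sum
of traces on $H^*(B,\Q)$. An automorphism $G$ of $H^1(B,\Q)$ extends to an
automorphism $\Lambda G$ of the algebra $H^*(B,\Q)$, and
$\str\Lambda G=\det(1-G)$.

\begin{proposition}\label{trace}
Let $\omega_1,\omega_2$ be adapted forms with the same rational cohomology
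class, and $m(\omega_1)\neq0$. Let $f$ be a diffeomorphism of $M$ with
$f^*\omega_2=\omega_1$ and $f^*h\equiv h\pmod 2$. Let $G$ be an automorphism of
$H^1(B,\Q)$ which preserves the symplectic form dual to $\beta$ and takes
$m(\omega_1)$ to $m(\omega_2)$. Then
\[
\str\big(P^tf^*P\circ\Lambda G\big)=0.
\]
\end{proposition}

\pf Write $B=V/\Pi$, and let $g\in Sp(V,\beta)$ be the rational map with
$g^*=G^{-1}$. Put $B':=V/(2\Pi\cap2g^{-1}\Pi)$. The maps $\Id$ and $g$ induce
finite coverings $p_1,p_2:B'\to B$ preserving $\beta$, and
$p_1^*=p_2^*\circ\Lambda G$. Consider the Lagrangians
\[
L_1:=(\Id\times p_1)^{-1}(\Gamma),\qquad L_2:=(f\times p_2)^{-1}(\Gamma)
\]
in $(M\times B',\omega_1-\beta)$. We check the assumptions of Theorem
\ref{vanishing}.

A very general deformation of $M$ has no curves, and its K\"ahler forms are
deformation equivalent to $\omega_1$. Each $L_j$ is a $\C\PP^k$-bundle over
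$B'$, and the cohomology of its fibre is generated by $h$ or by $f^*h$. This
persists on covers, so (a) follows from Leray--Hirsch. Next, $w_2(C)$ is the
reduction of $c_1(T_p)$. The class $c_1(T_p)-(k+1)h$ comes from $H^2(B,\Z)$,
and becomes even under both $p_j^*$. Hence both $w_2(L_j)$ are restrictions of
$(k+1)h$, which is (b). The Maslov classes are $p_1^*m(\omega_1)$ and
$p_2^*m(\omega_2)$. They are equal and non-zero, which is (c).

We conclude that $[L_1]\cdot[L_2]=0$. As correspondences
$H^*(B')\to H^*(M)$, the cycles $L_1$ and $L_2$ act by $Pp_{1!}$ and
$f^*Pp_{2!}$. The Lefschetz formula gives
\[
\pm[L_1]\cdot[L_2]=\str\big(p_1^*P^tf^*Pp_{2!}\big)
=\str\big(P^tf^*P\,p_{2!}p_1^*\big),
\]
and $p_{2!}p_1^*=\deg(p_2)\,\Lambda G$. \eop

\section{Teichm\"uller space of symplectic structures}\label{sec-teich}

\subsection{Symplectic structures of K\"ahler type}

Let $\epsilon$ be the operator equal to $(-1)^d$ on $H^d(M,\R)$. The comparison
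of monodromy with $\mathfrak g$ in the next proof is a known argument; compare
\cite{So}.

\begin{lemma}\label{parity}
Let $\omega$ be a K\"ahler form with rational class $v$ on a simple
hyperk\"ahler manifold $M$, $b_2(M)\geq6$. Then $\epsilon$ is a real linear
combination of operators $f^*$, where $f$ is a symplectomorphism of
$(M,\omega)$ acting trivially on $H^2(M,\Z/2)$.
\end{lemma}

\pstep The span $\mathcal A$ of these operators is an associative algebra. Let
$\mathfrak g_v\cong\mathfrak{so}(v^\bot)$ be the annihilator of $v$ in
$\mathfrak g$. We claim that each rational nilpotent $\nu\in\mathfrak g_v$ lies
in $\mathcal A$.

By Theorem \ref{monodromy}, after replacing $\nu$ by a multiple, there is a
diffeomorphism $f$ preserving $\Teich$ and acting on $H^2$ as $\exp\nu$. It
preserves $\K$ and $v$. By Theorem \ref{sheet}, we can change $f$ by an isotopy
so that $f^*\omega=\omega$.

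The algebra automorphism $\kappa:=f^*\exp(-\nu)$ of $H^*(M,\Q)$ is trivial on
$H^2$. So it commutes with the Lefschetz operators, with their duals, and hence
with $\mathfrak g$. It therefore preserves the Hodge and Lefschetz
decompositions, and the positive definite Hodge--Riemann metric. The
eigenvalues of $\kappa$ are those of the integral operator $f^*$, and all have
absolute value 1. By Kronecker's theorem, $\kappa$ has finite order. Thus some
power $f^j$, $j>0$, acts on $H^*(M,\R)$ as $\exp(j\nu)$, and trivially on
$H^2(M,\Z/2)$. The logarithm of a unipotent operator is a polynomial in it, so
$\nu\in\mathcal A$.

\step2 The rational quadratic space $v^\bot$ is indefinite of rank at least 5.
By Meyer's theorem it is isotropic, so $\mathfrak g_v$ contains non-zero
rational nilpotent elements. Their span is invariant under the Zariski dense
group of rational points of $SO(v^\bot)$. As $\mathfrak g_v$ is simple, they
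span it. Hence $\mathfrak g_v\subset\mathcal A$. The class $v$ has type
$(1,1)$, so $W\in\mathfrak g_v$, and $\epsilon=\exp(\pi W)\in\mathcal A$. \eop

\begin{theorem}\label{rigid}
Let $C$ be a ruled torus in a simple hyperk\"ahler manifold $M$,
$b_2(M)\geq6$. If an adapted form $\omega$ is of K\"ahler type, then
$m(\omega)=0$.
\end{theorem}

\pf Let $\omega$ be K\"ahler for a complex structure $I'$, about which we
assume nothing else. The manifold $(M,I')$ is simply connected, and has the
Chern classes of $(M,\Re\Omega)$. So $c_1=0$ and
$\chi(\mathcal O)=n+1\geq3$. It is not a non-trivial product: otherwise
$\int_Ma^{2n}$ would factor into polynomials in disjoint sets of variables,
whereas it is a power of an irreducible non-degenerate quadratic form. Holonomy
$SU(2n)$ would give $\chi(\mathcal O)=2$. By the decomposition theorem
\cite{Be}, $(M,I')$ is simple hyperk\"ahler.

Its K\"ahler sheet is open, so by Lemma \ref{perturb} we may assume that
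$[\omega]$ is rational. Suppose that $m(\omega)\neq0$. Proposition \ref{trace}
with $G=\Id$ shows that $\str(P^tf^*P)=0$ for all $f$ as in Lemma \ref{parity}.
By linearity, $\str(P^t\epsilon P)=0$. But $P$ has even degree, so
\eqref{euler} gives $\str(P^t\epsilon P)=c\dim H^*(B)\neq0$. \eop

\subsection{Non-separable points}

\begin{theorem}\label{general}
Let $M$ be a simple hyperk\"ahler manifold with $b_2(M)\geq6$, containing a
ruled torus $C\to B$. Then the class $v=[\Re\Omega]$ contains symplectic forms
$\omega_u$, $u\in H^1(B,\Z)$, with properties (i)--(iii) of Theorem \ref{main}.
\end{theorem}

\pstep Put $\omega_0:=\Re\Omega$, and for $u\neq0$ let $\omega_u$ be its twist
from Proposition \ref{twist}. Theorem \ref{rigid} gives $m(\omega_0)=0$, hence
$m(\omega_u)=ku$. The same theorem now gives (i).

For small $s>0$, the form $\omega_0+s\eta$ belongs to the open set $\K$. By
Proposition \ref{twist}, its isotopy class converges to that of every
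$\omega_u$ as $s\to0$. So the $\omega_u$ are limits of forms from $\K$, lie in
the component of $\K$, and cannot be separated from one another.

\step2 To finish (ii), suppose that $f^*\omega_{u'}=\omega_u$ with
$f\in\Diff_0$ and $u\neq u'$. By (i), both $u$ and $u'$ are non-zero. By Lemma
\ref{perturb} we may assume that $v$ is rational. Proposition \ref{trace} and
\eqref{euler} give $\det(1-G)=0$ for every symplectic automorphism $G$ of
$H^1(B,\Q)$ with $Gu=u'$.

However, there is such a $G$ without the eigenvalue 1. If $u'=\lambda u$, let
$G$ have eigenvalues $\lambda,\lambda^{-1}$ on a symplectic plane containing
$u$. If $u$ and $u'$ are independent, put $Gu=u'$ and $Gu'=-u$; when their span
is isotropic, let $G$ act contragrediently on a dual isotropic plane. In all
cases put $G=-\Id$ on the symplectic complement. This contradiction proves
(ii).

\step3 Let $U\subset z^\bot$ be the smallest rational subspace of $H^2(M,\R)$
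containing $v$. Any diffeomorphism which fixes $v$ acts trivially on $U$.
Choose a rational $v_0\in U$ which induces a non-degenerate form $\beta_0$ on
$B$. Choose a prime $\ell\nmid2c$ such that $\beta_0$ is integral and
unimodular over the local ring $\Z_{(\ell)}$, and a primitive
$u\in H^1(B,\Z)$. To prove (iii), it suffices to show that each
symplectomorphism class contains only finitely many of the forms
$\omega_{\ell^ju}$, $j\geq0$.

Suppose that infinitely many of them are symplectomorphic to one form. Two of
these symplectomorphisms act in the same way on the finite group
$H^*(M,\Z)\otimes\Z/2\ell$. Hence there are $i<j$ and a diffeomorphism $f$,
trivial on this group, with $f^*\omega_{\ell^ju}=\omega_{\ell^iu}$. By
\eqref{euler},
\begin{equation}\label{congruence}
P^tf^*P\equiv c\cdot\Id\pmod\ell\qquad\text{on }H^*(B,\Z).
\end{equation}

\step4 By weak approximation, $U$ contains rational vectors arbitrarily close
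to $v$ in the real topology and to $v_0$ in the $\ell$-adic one. Using Lemma
\ref{perturb}, we may therefore assume that $v$ is rational and that $\beta$ is
unimodular over $\Z_{(\ell)}$. Extend $u$ to a symplectic basis
$u,u^\vee,e_3,\dots,e_d$ of $H^1(B,\Z_{(\ell)})$. Put $\lambda:=\ell^{j-i}$ and
\[
Gu=\lambda u,\qquad Gu^\vee=\lambda^{-1}u^\vee,\qquad Ge_a=-e_a.
\]
The operator $\lambda\cdot\Lambda G$ preserves $H^*(B,\Z_{(\ell)})$. By
Proposition \ref{trace} and \eqref{congruence},
\[
0=\str\big(P^tf^*P\circ\lambda\Lambda G\big)\equiv c\lambda\det(1-G)
=-2^{d-2}c\,(1-\lambda)^2\pmod\ell.
\]
The right hand side is prime to $\ell$. This contradiction proves (iii). \eop

\noindent{\bf Proof of Theorem \ref{main}:} Take $z$ from Proposition
\ref{kummer}, and let $v\in\Pos\cap z^\bot$. Choose $v'$ orthogonal to $v$ and
$z$, with $q(v',v')=q(v,v)$. By Theorem \ref{loci}, some
$I\in\Teich_z^{\min}$ has a holomorphic symplectic form of class $v+iv'$. The
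manifold $(M,I)$ contains a ruled torus with $H^1(B,\Z)=\Z^4$, so Theorem
\ref{general} gives the forms $\omega_u$. For monodromy translates of $z$,
apply diffeomorphisms preserving $\Teich$.

It remains to prove density. Let $v\in\Pos$ be rational. The space $v^\bot$ has
signature $(2,4)$, so it is spanned by rational isotropic vectors. Choose one
of them, $e$, with $q(e,z)\neq0$, and a rational $y\in e^\bot$ with
$q(y,y)\neq0$. The skew operator $\nu(x):=q(x,e)y-q(x,y)e$ satisfies $\nu^3=0$
and $\nu^2z=-q(z,e)q(y,y)e\neq0$. By Theorem \ref{monodromy}, $\exp(j\nu)$ is a
monodromy operator for all sufficiently divisible $j$. As $j\to\infty$, the
hyperplanes orthogonal to $\exp(j\nu)z$ converge to $e^\bot$, which contains
$v$. Since rational vectors are dense in $\Pos$, the theorem follows. \eop

\end{document}
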